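# The Inclusion Problem for Vector Addition Systems Is Decidable up to Polynomial Distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Inclusion and equality of reachability sets of Vector Addition Systems (VASs) are undecidable. We prove that they become decidable, in every dimension, when each coordinate may be replaced by a polynomially related value. The proof gives a complete description of reachability sets at this precision. They are effectively finite unions of *cells*, which are defined by inequalities built from minimum, maximum, exponentiation and iterated fast-growing functions. Conversely, every finite union of cells is realized by a projection of a VAS Parikh image. We then prove a quantifier elimination theorem for these inequalities. It follows that the full first-order theory of VAS reachability up to polynomial distortion is decidable.

## 1. Introduction

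The reachability problem for Vector Addition Systems was solved by Mayr [22], Kosaraju [12] and Lambert [15] with what is now called the KLMST decomposition. It is Ackermann-complete [21, 4, 19]. The shape of the reachability set is less well understood. Leroux [16] deduced from the decomposition that this set is a finite union of pseudo-linear sets, each of which fills, in a weak sense, the interior of a linear set. This was enough to obtain Presburger inductive invariants, and finer descriptions of the same kind followed [17, 7].

These descriptions do not say how close to the boundary of the linear set the reachable configurations come. Yet it is near the boundary that a VAS computes polynomials, exponentials and towers. An exact description that supports comparisons cannot be computed, because inclusion and equality of reachability sets are undecidable by theorems of Rabin and Hack [8]. First-order properties of reachability are undecidable as well [5].

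We show that this obstruction disappears when polynomially related numbers are identified. Write $X\sqsubseteq Y$ if there is $C$ such that for every $x\in X$ some $y\in Y$ satisfies
$$(x_i+2)^{1/C}\le y_i+2\le (x_i+2)^C\quad\text{for every } i .$$
Each coordinate is compared at its own scale. For instance, the three sets defined by $z\le x2^r$, by $z\le x^r$ and by $z\le x^{2^r}$ remain distinct. We prove three results.

- Up to this distortion, the sets definable by VAS reachability are exactly the finite unions of cells, and the cells can be computed (Theorem 7.3).
- The first-order theory of these sets, interpreted over polynomial orders of magnitude, is decidable (Theorem 8.3).
- In particular, $\sqsubseteq$ is decidable between reachability sets (Corollary 8.4).

The closest earlier results concern functions of one variable. Unbounded weakly computable functions grow at least linearly [20]. The termination time from configurations of size $n$ is polynomial or at least exponential [18]. Its degree is computable in the first case [24, 2], and its Grzegorczyk level can be determined [13]. We treat exact reachability, with any number of coordinates of unrelated sizes.

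Several ideas come from earlier work. The recursion over strongly connected subgraphs follows [18, 24, 13], and Lemma 4.1 plays the role of Zuleger's layered paths [24]. Section 7 combines a state equation with a forward and a backward condition, as Fraca and Haddad do for continuous nets [6]. Section 8 is in the spirit of Kuhlmann's work on contractions [14].

*Outline of the paper*: Section 2 introduces VAS-definable sets and magnitudes, and Section 3 introduces cells. Section 4 turns solutions of linear equations into cycles. Section 5 studies the iteration of these cycles. Section 6 computes how high a counter can rise from a given configuration. Section 7 applies this to the KLMST decomposition. Section 8 eliminates quantifiers.

## 2. Vector Addition Systems and Magnitudes

We write $\mathbb N_2=\{2,3,\dots\}$. Orders and operations on vectors, including powers $y^C$, are component-wise. The characteristic vector of $E$ is $\mathbf 1_E$, and $\min_E y=\min_{i\in E}y_i$. An empty minimum is $\infty$. The $r$-th iterate of $f$ is $f^{(r)}$, and logarithms are in base 2.

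The letters $A,B,C$ denote positive integer constants that depend only on the systems and terms under discussion. The value of $C$ may increase from one occurrence to the next.

### 2.1. Definable sets

A VAS is a finite family of vectors of $\mathbb Z^d$, indexed by letters and acting on $\mathbb N^d$ by addition. The language $\mathcal L(s,\mathcal V,s')$ consists of the words that lead from $s$ to $s'$ without leaving $\mathbb N^d$.

**Definition 2.1.** A set $X\subseteq\mathbb N^n$ is *VAS-definable* if it is the image of the Parikh image of some $\mathcal L(s,\mathcal V,s')$ under a linear map with coefficients in $\mathbb N$.

Control states can be simulated [10], so we use them freely. Reachability sets are VAS-definable: at the end of a run, empty the counters and count the decrements. The same construction applies to reachability relations, to their intersections with semilinear sets, and to projections and finite unions.

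Two vectors $x,y$ are *$C$-close* if $x+2\le(y+2)^C$ and $y+2\le(x+2)^C$. Thus $X\sqsubseteq Y$ means that, for some $C$, every vector of $X$ is $C$-close to a vector of $Y$. We call $X$ and $Y$ *equivalent* if $X\sqsubseteq Y\sqsubseteq X$.

### 2.2. Magnitudes

Let ${}^*\mathbb N$ be an ultrapower of $\mathbb N$ by a non-principal ultrafilter on $\mathbb N$, and let ${}^*X$ be the extension of a set $X$. Statements proved for all integers and all runs transfer to the ultrapower. Constants are always standard.

The *magnitude* $[x]$ of $x\in{}^*\mathbb N$ is the class of the numbers that are $C$-close to $x$ for some standard $C$. Magnitudes form a linear order $\mathcal M$, whose least element $0$ is the class of the standard numbers. For $X\subseteq \mathbb N^n$ we put $[X]=\{[x]\mid x\in{}^*X\}\subseteq\mathcal M^n$.

**Lemma 2.2.** *We have $X\sqsubseteq Y$ if and only if $[X]\subseteq[Y]$.*

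*Proof.* The direct implication is transfer. Conversely, suppose that for each $C$ some $x_C\in X$ is $C$-close to no vector of $Y$. The sequence $(x_C)$ defines $x\in{}^*X$ with $[x]\notin[Y]$. ∎

### 2.3. Systems

A *system* $K$ is a finite strongly connected graph whose transitions $t\in T$ carry displacements $\delta(t)\in\mathbb Z^D$, where $D$ is a finite set of counters. A *proper subsystem* is a strongly connected subgraph with fewer transitions. The system $K\setminus\Omega$ is obtained by forgetting the counters of $\Omega$. Inductions on systems are on $|T|+|D|$.

A *run* is a path with an initial vector such that all visited vectors are non-negative. Its *height* $h_i$ is the maximum of $2$ and of the values of counter $i$. Its *rate* is $2$ plus the least number of occurrences of a transition of $K$.

A *cycle* is any closed path. It *leads from $v$ above $u$* if it can be executed from $v$ and ends at a vector $\ge u$. We say that $v$ *produces $z$ on $E$* if a cycle of length at most $Cz$ leads from $v$ above $z\mathbf 1_E$. Whenever we use this phrase, $C$ is independent of $v$ and $z$.

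Moving the base state of a cycle costs boundedly many steps and tokens. Our constants always absorb this cost. We also use two immediate facts.

- **(R1)** If $\sigma$ leads from $v$ above $u$, and $\sigma'$ from $v'$ above $u'$, then $\sigma\sigma'$ leads from $v+v'$ above $u+u'$.
- **(R2)** If $v$ produces $z$ on $E$, then so does $\min(v,Cz)$.

## 3. Terms and Cells

This section introduces the sets that serve as normal forms. For $a,b\in\mathbb N_2$ let
$$J_1(a,b)=a^b,\qquad F_k(a)=J_k(a,a),\qquad J_{k+1}(a,b)=F_k^{(b)}(a).$$
These functions are monotone, and we give them the value $\infty$ if an argument is $\infty$. They satisfy
$$J_k(a,b)\ge\max(a^2,2^b),\qquad F_k\le F_{k+1},\qquad F_k(a)\le J_k(2,a^2),\qquad J_k(a,b^C)\ge J_k(a,b)^C.$$
For $k\ge2$, the last inequality holds because $b^C\ge b+C-1$ and each application of $F_{k-1}$ at least squares.

A *term* is built from variables and $\infty$ with $\min$, $\max$ and the $J_k$. Variables range over $\mathbb N_2$. By induction, every term $t$ satisfies
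$$t(y^C)\ge t(y)^C\quad\text{(homogeneity)},\qquad t(\min(y,\theta))\ge\min(t(y),\theta)\quad\text{(truncation)}.$$
Each $J_k$ distributes over $\min$ and $\max$ in both arguments. We write $f\approx g$ if $f(y)\le g(y^C)$ and $g(y)\le f(y^C)$ for some $C$ and all $y$.

**Definition 3.1.** Let $S\subseteq\{1,\dots,n\}$, and let $\Phi=(\Phi_i)_{i\in S}$ be terms in variables indexed by $S$. The *cell* of $(S,\Phi)$ is the set of $x\in\mathbb N^n$ that vanish outside $S$ and for which $u=(x_i+2)_{i\in S}$ satisfies $u\le\Phi(u)$.

**Example 3.2.** The set $x_1+x_2\le2^{x_3}$ from the example of Hopcroft and Pansiot [10] is equivalent to the cell $u_1\le J_1(u_3,u_3)$, $u_2\le J_1(u_3,u_3)$, $u_3\le\infty$.

The next lemma is a form of Knuth's argument in [11].

**Lemma 3.3.** *Let $\Phi$ be a monotone map on $n$-tuples such that $\Phi(\min(u,\theta))\ge\min(\Phi(u),\theta)$. Then $\Phi^{(n)}(\infty,\dots,\infty)$ is the greatest solution of $u\le\Phi(u)$.*

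*Proof.* The iterates $u^k$ decrease and dominate every solution. Suppose $u^{k+1}\ne u^k$, and let $\theta$ be the least new value of a coordinate that changes. Then $\min(u^k,\theta)=\min(u^{k+1},\theta)$ is a solution, so that coordinate never changes again. Hence at most $n$ steps change something. ∎

**Corollary 3.4.** *Projections of cells are effectively cells.*

*Proof.* Add the inequalities $u_i\le v_i$ for the retained coordinates in $S$. The greatest solution is a vector of terms in $v$. The vector $v$ extends to a solution exactly when it is bounded by the corresponding terms, since truncation removes infinite values. ∎

**Lemma 3.5.** *If a vector $u$ over ${}^*\mathbb N_2$ satisfies $u\le\Phi(u^C)$, then some $v$ with $[v]=[u]$ satisfies $v\le\Phi(v)$.*

*Proof.* Let $\theta_1<\dots<\theta_p$ be the magnitudes that occur in $u$. We give a common value $N_l\in\theta_l$ to all coordinates of magnitude $\theta_l$, choosing $N_p$ first and $N_1$ last.

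Let $[u_i]=\theta_l$. Write $\Phi_i$ as a maximum of minima of terms without $\min$ or $\max$. In one of these minima, every term $t$ satisfies $t(u^C)\ge u_i$. If $t$ contains a variable of magnitude at least $\theta_l$, then $t(v)\ge N_l$. Otherwise, homogeneity gives $t(v)\ge N_l$ as soon as $N_1,\dots,N_{l-1}$ are large enough within their magnitudes. ∎

The following construction uses classical weak computers [8, 23].

**Proposition 3.6.** *Every finite union of cells is equivalent to a VAS-definable set.*

*Proof.* We build programs $W_k$, with two inputs and an output $z$, that have two properties.

- From inputs $a,b\ge2$, the output can reach $J_k(a,b)$.
- If the second input initially holds at most $b$ tokens, and all other counters together hold at most $a$, then the total never exceeds $J_k(a^C,b^C)$.

Each round of $W_k$ spends one token of the second input. The program $W_1$ increments $z$ once, and then weakly multiplies $z$ by its first input in each round.

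The program $W_{k+1}$ moves its first input to $z$. In each round it moves $z$ to both inputs of a copy of $W_k$, runs that copy, and moves the result back to $z$. Apart from the second input, a round takes a total of $m\ge2$ tokens to at most $F_k((2m)^C)$. This is at most a fixed iterate of $F_k$ at $m$, so both properties follow.

By composition, every term $t$ has a weak computer whose largest output lies between $t(u)$ and $t(u^C)$. A program can therefore guess $u$, evaluate each $\Phi_i(u)$ weakly, subtract $u_i$ from the result, and empty all counters. It accepts every solution of $u\le\Phi(u)$, and only solutions of $u\le\Phi(u^C)$. Lemmas 3.5 and 2.2 conclude. ∎

Finally, terms are closed under iteration.

**Lemma 3.7.** *Let $g(X,y)$ be a term and let $G_y(X)=\max(X^2,g(X,y))$. One can compute a term $g^*(x,r,y)\approx G_y^{(r)}(x)$.*

*Proof.* For monotone maps $G_j(X)\ge X$ and $G=\min(G_1,\dots,G_n)$ we have
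$$G^{(r)}\le\min_jG_j^{(r)}\le G^{(nr)},$$
because some $G_j$ is applied in at least $r$ of $nr$ steps. By distributivity we may thus assume that $g$ contains neither $\min$ nor $\infty$. It then dominates all its subterms.

Let $a$ be the maximum of the subterms without $X$, omitted if there are none. Let $G'(X)$ be the maximum of $a$, of $J_1(X,2)$, and of one expression for each subterm $J_k(t_1,t_2)$ that contains $X$. This expression is $J_k(X,t_2)$ if $X$ does not occur in $t_2$, and $J_{k+1}(X,2)$ otherwise.

By induction on subterms, $G_y\le G'^{(C)}$. Conversely $G'\le G_y^{(C)}$, since in the second case $F_k(X)\le J_k(2,X^2)\le G_y^{(2)}(X)$.

Let $k$ be the largest index among the expressions $J_k(X,\cdot)$ of $G'$, and let $c$ be the maximum of the second arguments at that index. For $X\ge\hat x=\max(x,a)$ we have $G'(X)=J_k(X,c)$. Hence $G'^{(r)}(x)$ lies between the $(r-1)$-th and the $r$-th iterate of $J_k(\cdot,c)$ at $\hat x$.

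The $r$-th iterate is $\hat x^{c^r}$ if $k=1$, and $J_k(\hat x,cr)$ otherwise. Now $\hat c=\max(c,r)$ is a term, since $r$ absorbs the constant $2$. We take $g^*=J_1(\hat x,J_1(\hat c,r))$ if $k=1$, and $g^*=J_k(\hat x,\hat c)$ otherwise. ∎

## 4. Flows with Moments

The Parikh image of a cycle does not record how far the counters move in between. In this section we add linear data that controls this movement.

Fix a system $K$ and a state $o$. A *flow with moments* is a pair $(\kappa,\varphi)$, with $\kappa_t\in\mathbb Q$ and $\varphi_t\in\mathbb Q^D$ for $t\in T$, such that $\kappa$ satisfies Kirchhoff's law at every state and
$$\sum_{t\text{ enters }p}\bigl(\varphi_t+\kappa_t\delta(t)\bigr)=\sum_{t\text{ leaves }p}\varphi_t\qquad\text{for every }p\ne o.\tag{1}$$
At $o$, the left side then exceeds the right side by $\delta(\kappa)=\sum_t\kappa_t\delta(t)$.

A cycle on $o$, started from any integer vector, gives such a pair. Here $\kappa$ is its Parikh image, and $\varphi_t$ is the sum of the vectors from which $t$ is fired.

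**Lemma 4.1.** *Let $(\kappa,\varphi)$ be a flow with moments in which the $\kappa_t$ are positive integers and $|\varphi_{t,i}|\le h_i\kappa_t$, where $h_i\ge1$. Then $\kappa$ is the Parikh image of a cycle on $o$ with the following property. For every prefix there is $\tau\in[0,1]$ such that the displacement of the prefix differs from $\tau\delta(\kappa)$ by at most $Ch_i$ on each counter $i$.*

*Proof.* We use a rotor walk, as in [9]. Make $\kappa_t$ copies of $t$, and give the $j$-th copy the time $j/\kappa_t$. Fix a spanning tree directed towards $o$. At each state, sort the outgoing copies by time, with the tree transition last among those of time $1$. Start at $o$ and always follow the first unused copy. Since the last exits form a tree, this walk uses every copy [1].

Consider a prefix, and let $n_t$ be its number of occurrences of $t$. Let $\tau_p$ be the time of the last copy used at $p$, or $0$ if there is none. Write $\tau_t$ and $\tau'_t$ for the values at the source and the target of $t$. Then $\tau_t\kappa_t-1\le n_t\le\tau_t\kappa_t$.

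For a real $\lambda$, let $U=\{p\mid\tau_p>\lambda\}$. The prefix leaves $U$ at most once more than it enters $U$, and $\kappa$ is balanced across $U$. Hence
$$\sum_{t\text{ leaves }U}\kappa_t(\tau_t-\lambda)+\sum_{t\text{ enters }U}\kappa_t(\lambda-\tau_t)\le|T|+1.$$
All summands are non-negative. Taking $\lambda=\tau'_t$, or letting $\lambda$ increase to $\tau'_t$, gives $\kappa_t|\tau_t-\tau'_t|\le|T|+1$ for every $t$.

The displacement of the prefix is therefore $\sum_t\tau'_t\kappa_t\delta(t)$ up to a constant. Multiplying the equation at each state $p$ by $\tau_p$ and summing gives
$$\sum_t\tau'_t\kappa_t\delta(t)=\tau_o\delta(\kappa)+\sum_t(\tau_t-\tau'_t)\varphi_t .$$
The last sum has absolute value at most $Ch_i$ on counter $i$. ∎

We next replace linear equations by inequalities in $\min$ and $\max$. Consider a rational polyhedral cone in a non-negative orthant, and delete the coordinates that vanish on it. Fix finitely many non-zero integer generators $g$, and put $u_g=\min\{u_c\mid g_c>0\}$. The *support inequalities* are
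$$u_c\le\max\{u_g\mid g_c>0\}.$$
They are preserved when a monotone function is applied to all coordinates of $u$. Moreover:

- **(S1)** For every $\xi=\sum_g\lambda_gg$ in the cone, they have a solution with $u\le\xi\le Cu$, namely $u_c=\max\{\lambda_g\mid g_c>0\}$.
- **(S2)** For every integer solution $u$, the integer point $\xi=\sum_gu_gg$ of the cone satisfies $u\le\xi\le Cu$.

Apply this to the cone of non-negative $(\kappa,\varphi,a,b)$ such that $(\kappa,\varphi)$ is a flow with moments and $b=a+\delta(\kappa)$. No coordinate vanishes on this cone. For $y\in\mathbb N_2^D$, add to the support inequalities
$$u_{a_i}\le y_i,\qquad u_{\varphi_{t,i}}\le y_i\,u_{\kappa_t}.\tag{2}$$
For non-empty $E\subseteq D$, let $P_E(y)$ be the minimum of the coordinates $b_q$, $q\in E$, of the greatest solution. By Lemma 3.3, $P_E$ is a computable maximum of minima of products of variables.

**Lemma 4.2.**

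*(a) If $z\le P_E(y)$, then $Cy$ produces $z$ on $E$.*

*Now consider a run of rate $r$ and heights $h$ that starts below $y$.*

*(b) If $z\le\min_Eh$, and every counter satisfies $h_i\le y_i$ or $z\le ry_i$, then $z\le CP_E(y)$.*

*(c) Either $\min(r,\min_Eh)\le C\max y$, or some cycle through all transitions has a displacement that is non-negative, and positive on $E$.*

*Proof.* (a) Truncate the greatest solution at $z$ and apply (S2). This gives a point with $1\le\kappa_t\le Cz$, $a\le Cy$, $b\ge z\mathbf 1_E$ and $\varphi_{t,i}\le Cy_i\kappa_t$. Apply Lemma 4.1.

(b) Take the run and, for each $q\in E$, a prefix that maximizes $q$. Extend each of them by bounded paths into a cycle on $o$ through all transitions, raising the initial counters by a constant. The sum of the resulting points of the cone satisfies
$$a\le Cy,\qquad b_q\ge h_q\ \ (q\in E),\qquad\kappa_t\ge r,\qquad\varphi_{t,i}\le Ch_i\kappa_t.$$
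Let $u$ be given by (S1). Under either alternative for $i$, the vector $\min(u,z)$ satisfies (2) with $Cy$ in place of $y$. Hence $z/C\le P_E(Cy)$, and $P_E(Cy)$ is at most a constant times $P_E(y)$.

(c) Decompose the same point into generators. Those with $a\ne0$ have coefficients at most $C\max y$. If the stated bound fails, the sum of the other generators is positive on every $\kappa_t$ and on every $b_q$ with $q\in E$. Euler's lemma gives the cycle. ∎

## 5. Pumps

In this section we compute a term $\rho_E$ that bounds the counters of $E$, and up to which one of them can be raised from $Cz^{2/3}$ to $z$. We obtain it by iterating the cycles of Section 4.

### 5.1. Rounds

A system is *$M$-recurrent*, for $M\subseteq D$, if some cycle through all transitions has displacement zero outside $M$. This is decidable by linear programming.

**Lemma 5.1.** *Consider a run of rate $r$ and heights $h$.*

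*(a) It splits into at most $Cr$ pieces, each a single transition or a run of a proper subsystem.*

*(b) If $h_i^{2|D|+2}<r$ for all $i\notin M$, then $K$ is $M$-recurrent.*

*Proof.* For (a), cut at the least used transition, and at every change of strongly connected component of the remaining graph. For (b), we may assume $M\ne D$. Every transition is then fired twice with the same values outside $M$. Merge the resulting cycles by Euler's lemma. ∎

For $w\in\mathbb N_2\cup\{\infty\}$, define the vector $y[w,C]$ by
$$y[w,C]_i=y_i\min(y_i,w)^C.$$

**Lemma 5.2.** *Let $K$ be $M$-recurrent, let $E\subseteq M$, and let $2\le r\le\min(w,\min_My)$. Let $0=X_0<\dots<X_n$ with $n\le Br$, where every step but possibly the last at least doubles. Suppose that $y[w,B]+X_{j-1}\mathbf 1_E$ produces $X_j$ on $E$ for each $j$. Then $y[w,C]$ produces $X_n$ on $E$.*

*Proof.* Add to $M$ all counters with $y_i\ge r$, and put $v=y[w,B]$. Then $v_i\le r^{B+1}$ for $i\notin M$. We repair these counters after each round.

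The displacements outside $M$ of the cycles on $o$ form a group $\Gamma$. Indeed, the Parikh image of any cycle can be subtracted from a large multiple of the one that witnesses recurrence. The pairs $(p,m)$ of non-negative integer vectors with $p-m\in\Gamma$ form a finitely generated monoid. For each generator $(p,m)$, fix a cycle of displacement $m-p$ outside $M$.

Let $\sigma_j$ be the cycle of round $j$. Decompose into generators the pair formed by the positive and negative parts of its displacement outside $M$. At most $C\min(|\sigma_j|,r^{B+1})$ of these generators have $m\ne0$.

Append their cycles to $\sigma_j$, spreading each kind evenly, so that the counters stay within a constant of a straight segment. The total displacement of the round is now non-negative outside $M$.

It thus suffices to start with $v_i+C$ tokens outside $M$, and with $n(v_i+Cr^{B+1})$ tokens on $M$. This vector is at most $y[w,C]$. The total length is at most $C\sum_jX_j\le 3CX_n$. ∎

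### 5.2. Definition and soundness

A *pump* for $(K,E)$ is a finite set $\Pi$ of expressions, called *monomials*, that is obtained by the rules below. Its value $\Pi(y)$ is the minimum of their values. A monomial is either *plain*, that is, a product of variables, or of the form $y_j\cdot c^{y_m}$. If a monomial is a product $y_i\cdot c$, we call $y_i$ a *factor* and $c$ its *cofactor*.

**(P1)** Each of the minima that make up $P_E$ is a pump for $(K,E)$.

**(P2)** Choose the following data.

- A set $\Pi_1$ with no monomial equal to a single variable $y_i$, $i\in E$. It is either given by (P1) for $(K,E)$, in which case $E'=E$, or it is a pump for $(K',E')$ with $K'$ a proper subsystem and $\emptyset\ne E'\subseteq E$.
- A pump $\Pi_2$ for $(K\setminus E',E\setminus E')$, or $\Pi_2=\emptyset$ if $E'=E$.
- A set $M\supseteq E$ such that $K$ is $M$-recurrent.

For each monomial of $\Pi_1$ that has a factor in $E$, fix such a factorization $y_i\cdot c$, and replace the monomial by all $y_j\cdot c^{y_m}$ with $j\in E$ and $m\in M$. The result, together with $\Pi_2$, is a pump for $(K,E)$.

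Intuitively, $\Pi_1$ multiplies the counters of $E'$, then $\Pi_2$ spends them to raise the rest of $E$, and this is repeated $y_m$ times.

There are finitely many pumps, and they are computable. By induction, a monomial of a pump for $(K,E)$ that has no factor in $E$ is plain.

**Lemma 5.3.** *Let $\Pi$ be a pump for $(K,E)$ and let $w\in\mathbb N_2$. If $z\le\Pi(y)$ and $z\le2^w\min_Ey$, then $y[w,C]$ produces $z$ on $E$.*

*Proof.* Rule (P1) is covered by Lemma 4.2(a). For (P2), let $x=\min_Ey$ and $r=\min(w,\min_My)$. Let $\gamma\ge2$ be the minimum of $2^w$ and of the values $c(y)$ of the chosen cofactors. Then $z\le x\gamma^r$, since either $\gamma^r\ge2^w$ or $x\gamma^r$ is the value of a monomial of $\Pi$.

By induction applied to $\Pi_2$, the vector $y[w,C]$ produces any $X'\le z$ on $E\setminus E'$ in $K\setminus E'$. This cycle has length at most $CX'$. Hence, for some constant $A$, the vector $y[w,C]+AX'\mathbf 1_{E'}$ produces $X'$ on $E$ in $K$.

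Let $\lambda=\lfloor(2^B\gamma)^{1/3}\rfloor$, where $B$ is a large constant, so that $\lambda\ge\max(A,2)$, $2^B\ge A$ and $\lambda^3\ge\gamma$. We describe a round from a level $X\ge x$ to the level $X'=\min(z,\lambda X)$.

Put $y'=\max(2^By,\lceil X/\lambda\rceil\mathbf 1_E)$ and $w'=\lceil3\log\lambda\rceil\le w+B$. Multiplying all variables by $2^B$ multiplies every monomial and every chosen cofactor by at least $2^B$. Therefore
$$\Pi_1(y')\ge\min(2^Bz,\lambda^2X)\ge AX',\qquad 2^{w'}\min\nolimits_{E'}y'\ge AX'.$$
By induction, $y'[w',C_1]$ produces $AX'$ on $E'$, where $C_1$ does not depend on $B$. For $B$ large we have $2w'^{C_1}\le\lambda$, and so $y'[w',C_1]\le y[w,C]+X\mathbf 1_E$.

Thus $y[w,C]+X\mathbf 1_E$ produces $X'$ on $E$. At most $3r$ rounds lead from $x$ to $z$, and Lemma 5.2 concludes. ∎

### 5.3. Completeness

A *cut* is an initial segment $I$ of ${}^*\mathbb N$ that contains $1$ and is closed under addition. Its *stabilizer* $Z=\{u\mid uI\subseteq I\}$ is a cut contained in $I$ and closed under multiplication.

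**Lemma 5.4.** *Let $I$ be a cut different from its stabilizer $Z$. Consider a nonstandard run of heights $h$ whose initial values lie in $I$, and assume that $E=\{i\mid h_i\notin I\}$ is non-empty. Then there are a pump $\Pi$ for $(K,E)$, numbers $x\in I$ and $w\in Z$, and a standard $C$ such that $\Pi(y')\notin I$, where $y'$ equals $x$ on $E$ and $h[w,C]$ elsewhere.*

*Proof.* We use induction on $K$. Note that $x,w,C$ may always be increased.

Choose $x\in I\setminus Z$ above the initial values and above the $h_i$ with $i\notin E$. Only finitely many plain monomials in variables outside $E$ occur in pumps of $K$ and of its subsystems. We can therefore also require:

$(*)$ if such a monomial exceeds $x$ at $h$, then its value at $h$ is not in $I$.

Let $y$ equal $x$ on $E$ and $h$ elsewhere, and let $r$ be the rate of the run.

Suppose first that $r\notin Z$. Increase $x$ so that $rx\notin I$. Lemma 4.2(b), with $z=\min(rx,\min_Eh)$, gives $P_E(y)\notin I$. Rule (P1) concludes.

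Now assume $r\in Z$, and let
$$Z'=\{u\mid u^{r^n}\in Z\text{ for every standard }n\}.$$
We claim that there is $\Pi_1$ as in (P2) such that, at a suitable $y'$, the monomials without a factor in $E$ are not in $I$, and the chosen cofactors are not in $Z'$.

*Case $2\notin Z'$.* Then $r$ is nonstandard. Lemma 4.2(b), with $z=rx\in I$, gives a pump $\Pi_1$ from (P1) with $\Pi_1(y)\ge rx/C>x$. None of its monomials is a single variable of $E$. The cofactors are thus at least $2$, hence outside $Z'$. The other monomials are handled by $(*)$.

*Case $2\in Z'$.* Then $Z'$ is a cut closed under multiplication. Split the run as in Lemma 5.1(a). Let $x_j$ be the maximum of $x$ and of all counter values in the first $j$ pieces.

The product of the at most $Cr$ ratios $\lceil x_{j+1}/x_j\rceil$ is not in $Z$, so the largest ratio is not in $Z'$. Fix $j$ that realizes it. Since $x$ is nonstandard, the corresponding piece is not a single transition. It is therefore a run of a proper subsystem $K'$.

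Let $I'$ be the cut generated by $x_jZ'$. Its stabilizer is $Z'$, which differs from $I'$ because $x_j\notin Z$. The piece starts in $I'$ and leaves $I'$ on a non-empty set $E'\subseteq E$.

By induction there is a pump $\Pi_1$ for $(K',E')$ with $\Pi_1(y'')\notin I'$. All coordinates of $y''$ lie in $I'$. Outside $E$ we have $y''\le h[w,C]$ for some $w\in Z'$. There are two kinds of monomials in $\Pi_1$.

- A monomial without a factor in $E$ is plain. Its value at $y''$ is at most its value at $h$ times an element of $Z'$. Its value at $h$ thus exceeds $x$, and $(*)$ applies.
- For a monomial $y_i\cdot c$ with $i\in E$, we have $c(y'')\notin Z'$, and in particular $c\neq1$. If $c$ contains no variable of $E$, then $c(y')\ge c(y'')$. Otherwise $c(y')\ge x\notin Z'$.

This proves the claim.

If $E'\ne E$, apply the induction hypothesis to the whole run in $K\setminus E'$, with the cut $I$. This gives $\Pi_2$ with $\Pi_2(y')\notin I$.

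Let $M=E\cup\{i\mid h_i^{2|D|+2}\ge r\}$. The system is $M$-recurrent by Lemma 5.1(b), so (P2) yields a pump $\Pi$. It remains to check its new monomials.

Choose a standard $n$ with $c(y')^{r^n}\notin Z$ for all chosen cofactors. Take $w\ge r$, and increase $C$ so that $y'_m\ge r^n$ for all $m\in M$. For $m\in E$ this already holds, since $x\notin Z$. Now $c(y')^{y'_m}\notin Z$. By the definition of $Z$, we can increase $x$ within $I$ so that every $x\cdot c(y')^{y'_m}$ is outside $I$. ∎

A run is *$E$-bounded by $y$* if it starts below $y$, if $h_i\le y_i$ for $i\notin E$, and if $y_i=\max y$ for $i\in E$.

**Proposition 5.5.** *For non-empty $E\subseteq D$, one can compute a term $\rho_E$ with the following properties.*

*(a) Every run that is $E$-bounded by $y$ satisfies $\max_Eh\le\rho_E(y^C)$.*

*(b) If $z\le\rho_E(y)$, then $y^C+C\lceil z^{2/3}\rceil\mathbf 1_E$ produces $z$ on some counter of $E$.*

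*Proof.* Call a pump for $(K,E')$, with $E'\subseteq E$, *admissible* if each of its monomials can be written $y_i\cdot c$ with $i\in E$ and $c\ne1$. For each admissible pump, take the minimum of the cofactors that contain no variable of $E$. Let $\rho$ be the maximum of these minima and of $\min_Ey$.

Replacing products by maxima turns $\rho$ into a term $\rho_E\le\rho$ with $\rho_E\approx\rho$. It suffices to prove both properties for $\rho$.

(b) The case $z\le\min_Ey$ is trivial. Otherwise, take an admissible pump that realizes $\rho(y)$, and replace the coordinates of $y$ in $E$ by $\lceil\sqrt z\rceil$. Every monomial is now at least $z$. Apply Lemma 5.3 with $w=\lceil\log z\rceil$.

(a) Suppose that no $C$ works. Then some nonstandard run, $E$-bounded by some $y$, has a height $H$ outside the cut $Z$ generated by the numbers $\rho(y^C)$ with $C$ standard. This cut contains every $y_i$ and is closed under multiplication.

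Let $I$ be the cut generated by $\lfloor\sqrt H\rfloor Z$. Its stabilizer is $Z\ne I$, and $H\notin I$. Lemma 5.4 gives a pump $\Pi$ for some $(K,E')$, with $E'\subseteq E$, such that $\Pi(y')\notin I$. Here all coordinates of $y'$ lie in $I$, and $y'\le y^C$ outside $E$.

A monomial without a factor in $E$ would be plain, and its value would lie in $Z$. Hence every monomial is $y_i\cdot c$ with $i\in E$ and $c(y')\notin Z$. So $\Pi$ is admissible and $\rho(y^C)\notin Z$, a contradiction. ∎

## 6. Heights of Runs

Proposition 5.5(b) lets us recover a polynomial loss in a constant number of rounds. We can therefore iterate bounds that are only known up to $\approx$.

**Theorem 6.1.** *For every system $K$ and counter $q$, one can compute a term $H^K_q$ with the following properties.*

*(a) Every run that starts below $y$ satisfies $h_q\le H^K_q(y^C)$.*

*(b) If $z\le H^K_q(y)$, then $y^C$ produces $z$ on $q$.*

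The proof is by induction on $K$. If $K$ has no transition, take $H^K_q=y_q$. Otherwise, assume the theorem for all smaller systems. We first treat the lowest counter of a set $E$.

**Lemma 6.2.** *For non-empty $E\subseteq D$, one can compute a term $\Theta^K_E$ with the following properties.*

*(a) Every run that is $E$-bounded by $y$ satisfies $\min_Eh\le\Theta^K_E(y^C)$.*

*(b) If $z\le\Theta^K_E(y)$, then $y^C$ produces $z$ on $E$.*

*Proof.* Linear programming decides whether the cycle of Lemma 4.2(c) exists. If it does, take $\Theta^K_E=\infty$ and iterate that cycle.

Otherwise, let $g(X,y)$ be the maximum of $X$ and of the terms $H^{K'}_q$, for $q\in E$ and $K'$ a proper subsystem, with $X$ substituted for the variables of $E$. Let $G_y$ and $g^*$ be as in Lemma 3.7. Let $R(y)$ be the maximum of $\min_My$ over all $M\supseteq E$ such that $K$ is $M$-recurrent. We put
$$\Theta^K_E(y)=\min\Bigl(\rho_E(y),\ \min_{p,q\in E,\ p\ne q}H^{K\setminus\{p\}}_q(y),\ g^*\bigl(\min\nolimits_Ey,R(y),y\bigr)\Bigr).$$

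(a) The first two bounds follow from Proposition 5.5 and the induction hypothesis. For the third, let $r$ be the rate of the run and let $x=\max y$. The bound is clear if $\min_Eh\le Cx$. By Lemma 4.2(c), we may thus assume $r\le Cx$.

Lemma 5.1(b), with $M=E\cup\{i\mid y_i^{2|D|+2}\ge r\}$, gives $r\le R(y)^C$. Split the run as in Lemma 5.1(a). If a piece starts with the counters of $E$ below $X$, then by induction it keeps them below $G_{y^C}^{(C)}(X)$. Hence $\min_Eh\le G_{y^C}^{(Cr)}(x)$, and Lemma 3.7 gives the third bound.

(b) Assume $z\ge2$. Let $p\in E$ and $X'\le z$. By induction, $y^C$ produces $X'$ on each other counter of $E$ in $K\setminus\{p\}$. These cycles have length at most $CX'$. So there is a constant $A$ such that
$$y^C+AX'\mathbf 1_{\{p\}}\ \text{ produces } X' \text{ on } E.\tag{3}$$

Let $Y=y^B$, where $B$ is a large constant. Then $Az\le\rho_E(Y)$ and $z\le G_Y^{(R(Y))}(\min_EY)$. With a supply of $Y^C$ tokens per round, two kinds of rounds are available for $X\ge\min_EY$.

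- From level $X$ on $E$, we reach level $X'=\min(z,\lceil X^{4/3}\rceil)$. Indeed, $C\lceil(AX')^{2/3}\rceil\le X$ when $B$ is large. Proposition 5.5(b) thus produces $AX'$ on some $p\in E$, and (3) applies.
- From level $X^C$ on $E$, we reach level $X'=\min(z,g(X,Y))$. Indeed, $AX'\le g(X^A,Y^A)$. Unless $g(X,Y)=X$, the theorem for a proper subsystem produces $AX'$ on some $p\in E$, and (3) applies.

A constant number of rounds therefore takes the level from $X$ to at least $\min(z,G_Y(X))$. A round of the second kind that does not double the level can be replaced by one of the first kind. Lemma 5.2 concludes, with the vector $Y$, with $w=\infty$ and with $r=R(Y)$. ∎

*Proof of Theorem 6.1.* Lemma 6.2 also holds for the systems $K\setminus\Omega$. Define
$$\Psi_q(y)=\max\Bigl(y_q,\ \max_{\Omega,E}\ \min\bigl(\min\nolimits_\Omega y,\ \Theta_E^{K\setminus\Omega}(y)\bigr)\Bigr),$$
where $\Omega$ and $E$ range over disjoint sets of counters with $q\in E$. We take $H^K=\Psi^{(2|D|)}$.

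(a) Replace $h$ by $\max(h,y)$. Let $\theta_1<\dots<\theta_n$ be the values that occur in $y$ and $h$, so that $n\le2|D|$. Put $y_{(j)}=\max(y,\min(h,\theta_j))$. Then $y_{(1)}=y$ and $y_{(n)}=h$.

For $j<n$, let $\Omega=\{i\mid y_i>\theta_j\}$ and $E=\{i\mid y_i\le\theta_j<h_i\}$. If $E$ is non-empty, the run of $K\setminus\Omega$ is $E$-bounded by $y_{(j)}$. Lemma 6.2(a) thus gives $y_{(j+1)}\le\Psi(y_{(j)}^C)$, and this also holds if $E$ is empty. By homogeneity, $h\le H^K(y^C)$.

(b) The property holds for $\Psi$, since the cycle of Lemma 6.2(b) takes at most $Cz$ tokens from $\Omega$.

Suppose that it holds for $\Psi^{(j)}$, and let $2\le z\le\Psi_q(\Psi^{(j)}(y))$. By truncation, homogeneity and (R2), the vector $\min(\Psi^{(j)}(y^C),Cz)$ produces $z$ on $q$. Each coordinate of this vector is produced from a fixed power of $y$ by a cycle of length at most $Cz$. Concatenate all these cycles using (R1). ∎

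## 7. Cells for Perfect MRGSs

We now pass from heights to exact reachability. We use the KLMST decomposition in the form given in [16, Section 3]: the language $\mathcal L(s,\mathcal V,s')$ is effectively a finite union of languages of *perfect marked reachability graph sequences* (MRGSs). We recall the properties that we need.

An MRGS consists of strongly connected graphs $G_j$, with input and output states $x_j,x'_j$, joined by letters $a_j$. In $G_j$, the counters outside a set $D_j$ are determined by the state. With the counters $D_j$, the graph is a system $K_j$.

An *accepted sequence* consists of runs from $s_j$ to $s'_j$ along paths $\pi_j$ from $x_j$ to $x'_j$, with $s_j=s'_{j-1}+\delta(a_j)$. Certain coordinates of $s_j$ and $s'_j$ have prescribed values, including all those outside $D_j$.

Let $\mu_j$ be the Parikh image of $\pi_j$. The vector $\xi=(s_j,\mu_j,s'_j)_j$ solves the linear *characteristic system*. It consists of the conditions above, of Kirchhoff's laws, and of $s'_j=s_j+\delta(\mu_j)$. We call such a vector *accepted*, and we call its unprescribed coordinates *free*.

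If the MRGS is perfect, then for every $c$ there is an accepted vector $\xi^c$ with two properties. All its free coordinates are at least $c$. Moreover, each of its paths $\pi_j$ starts with a cycle after which all counters of $D_j$ are at least $c$.

Fix a perfect MRGS. Let $Y_c$ be the set of solutions in $\mathbb N$ of the homogeneous characteristic system for which each $\mu_j$ is the Parikh image of a cycle of $K_j$ on $x_j$ that is executable from $s_j+c$.

**Lemma 7.1.** *There are $c_0$ and $\xi_*\in Y_{c_0}$ such that $Y=Y_{c_0}$ is at bounded Hausdorff distance from the set of accepted vectors, and $Y_k+k\xi_*\subseteq Y$ for every $k$. All transition coordinates of $\xi_*$ are positive.*

*Proof.* For large $c$, the vector $\eta=\xi^c-2\xi^0$ has positive free coordinates. By Euler's lemma, its transition coordinates describe paths from $x'_j$ back to $x_j$. Appending these paths shows that $\xi+\eta\in Y_{c_0}$ for every accepted $\xi$. Here $c_0$ is chosen to cover both the negative coordinates of $\eta$ and the needs of the return paths.

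Conversely, the cycles of an element of $Y_{c_0}$ can be inserted after the initial cycles of $\xi^{c_0}$. So all vectors of $\xi^{c_0}+Y_{c_0}$ are accepted.

Let $\xi_*=\xi^{c_0+1}+\eta$, with endpoints $s_j,s'_j$. Its $j$-th cycle is a product $\omega\omega'$ of two cycles. It goes from $s_j+c_0$ through $e+c_0$ to $s'_j+c_0$, where $e\ge1$ on $D_j$.

By monotonicity, $\omega^k\omega'^k$ goes from $ks_j+c_0$ through $ke+c_0$ to $ks'_j+c_0$. The cycle of an element of $Y_k$ can be inserted in the middle. ∎

Let $X$ be the image of the Parikh image of the MRGS language under the linear map of Definition 2.1. Let $o(\xi)$ be the image under that map of the letters counted by the $\mu_j$. By Lemma 7.1, $[X]=[o(Y)]$.

Consider the cone of non-negative vectors $((s_j,\mu_j,s'_j,\varphi_j)_j,o)$ that satisfy the homogeneous characteristic system, the equation $o=o(\xi)$, and equations (1) for $(\mu_j,\varphi_j)$ with base state $x_j$. Every element of $Y$ extends to a point of this cone.

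Delete the coordinates that vanish on the cone. No $\mu_{j,t}$ is deleted. Take one variable for each remaining coordinate, and a variable $h_{j,i}$ for each $i\in D_j$. If there are no variables, then $o(Y)=\{0\}$ is a cell, so we assume that there is at least one. Below, a deleted coordinate of $s_j$ or $s'_j$ is read as the minimum of all variables.

Let $K_j^+$ be $K_j$ with two families of additional counters. For each $i\in D_j$ there is a counter with the opposite displacements, and for each transition $t$ there is a counter that $t$ decrements. Define $K_j^-$ in the same way from the reverse of $K_j$, in which the displacements are negated.

Let $u\le\Phi(u)$ be the conjunction of the support inequalities of the cone and of
$$\varphi_{j,t,i}\le\max(h_{j,i},\mu_{j,t}),\qquad s_{j,i}\le h_{j,i},\qquad s'_{j,i}\le h_{j,i},\tag{4}$$
$$h_{j,i}\le H_i^{K_j^+}(s_j,h_j,\mu_j),\qquad h_{j,i}\le H_i^{K_j^-}(s'_j,h_j,\mu_j).\tag{5}$$
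Inequalities whose left side was deleted are omitted. By Corollary 3.4, projecting on the coordinates of $o$ gives a computable cell $W$, in which the deleted coordinates are $0$.

**Proposition 7.2.** *We have $[o(Y)]=[W]$.*

*Proof.* Take an element of ${}^*Y$, together with the moments and heights of its cycles, and raise all coordinates to at least $2$. The resulting vector satisfies $u\le\Phi(u^C)$. This follows from (S1), from $\varphi_{j,t,i}\le h_{j,i}\mu_{j,t}$, and from Theorem 6.1(a). Lemma 3.5 gives $[o(Y)]\subseteq[W]$.

Conversely, let $u$ be a solution of $u\le\Phi(u)$ over ${}^*\mathbb N_2$, with magnitudes $\theta_1<\dots<\theta_p$. We replace all coordinates of magnitude $\theta_l$ by a common $N_l\in\theta_l$, choosing $N_p$ first. Call the result $v$.

Once $N_l$ is chosen, consider a variable $h_{j,i}$ of magnitude $\theta_l$. By (5), homogeneity, Theorem 6.1(b) and (R2), the relevant coordinates of $\min(u^b,CN_l)$ produce $N_l$ on $i$, both in $K_j^+$ and in $K_j^-$, for some standard $b$. We choose the lower values $N_1,\dots,N_{l-1}$ so that $v\ge u^b$ on their coordinates. Then $\min(u^b,CN_l)\le Cv$.

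Since $v$ is a monotone image of $u$, it satisfies (4) and the support inequalities. Fix $j$ and drop it from the notation. By (R1) and (S2), there is a constant $A$ for which the following objects exist.

- A cycle $\alpha$ that leads from $Av_s$ above $v_h$.
- A cycle $\beta$ whose reverse leads from $Av_{s'}$ above $v_h$.
- An integer point $\xi$ of the cone, the same for all $j$, with $v\le\xi\le Av$ on the undeleted coordinates. We write $s,\mu,s',\varphi$ for its components.

Because of the additional counters, $\alpha$ and $\beta$ have Parikh images $\kappa^\alpha,\kappa^\beta\le Av_\mu\le A\mu$. For the same reason, and by (4), they stay between $-Av_h$ and $Av_h$ when $\alpha$ starts at $0$ and $\beta$ ends at $0$. The corresponding moments $\varphi^\alpha_t,\varphi^\beta_t$ thus have absolute value at most $A^2\mu_tv_h$.

For a standard $n$, consider the flow with moments
$$(\hat\kappa,\hat\varphi)=4nA(\mu,\varphi)-n(\kappa^\alpha,\varphi^\alpha)-n(\kappa^\beta,\varphi^\beta).$$
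We have $\hat\kappa\ge2nA\mu$. By (4), $\varphi_t\le A\mu_tv_h$, so that
$$|\hat\varphi_t|\le6nA^2\mu_tv_h\le3A\hat\kappa_tv_h .$$
Lemma 4.1 gives a cycle $\sigma$ of Parikh image $\hat\kappa$ that stays within $Cv_h$ of a straight segment. This constant $C$ does not depend on $n$, so we can choose $n\ge C$ for all $j$.

Put $k=nAN_1$. Started at $4nAs+k$, the cycle $\alpha^n\sigma\beta^n$ ends at $4nAs'+k$. These two vectors dominate $nAv_s$ and $nAv_{s'}$, also on deleted coordinates. By (R1), the parts $\alpha^n$ and $\beta^n$ stay non-negative, and both ends of $\sigma$ are at least $nv_h$. Hence $\sigma$ stays non-negative too.

We have shown that $4nA\xi\in{}^*Y_k$. By Lemma 7.1, $4nA\xi+k\xi_*\in{}^*Y$. The number $k$ has the least magnitude $\theta_1$, and $\xi_*$ vanishes on deleted coordinates. The image of this vector under $o$ therefore has the required magnitudes. ∎

Taking the union over the KLMST decomposition, and using Lemma 2.2 and Proposition 3.6, we obtain the structure theorem.

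**Theorem 7.3.** *Every VAS-definable set is equivalent to a finite union of cells, which can be computed. Conversely, every finite union of cells is equivalent to a VAS-definable set.*

**Remark 7.4.** Reachability sets of branching VASSs are sections of VASSs [3], so they are VAS-definable for each control state. They are therefore also equivalent to finite unions of cells. We do not claim effectiveness in that case.

## 8. The First-Order Theory of Magnitudes

It remains to compare cells. We express the operations $J_k$ by distances on $\mathcal M$, and we eliminate quantifiers.

### 8.1. Distances

For $x\ge2$, let $\lambda_1(x)=\lceil\log x\rceil$. For $k\ge2$, let $\lambda_k(x)$ be the least $n\ge0$ with $F_{k-1}^{(n)}(2)\ge x$. These maps are monotone and take every positive value. For $x\le x'$, define
$$d_1([x],[x'])=\bigl[\lceil\lambda_1(x')/\lambda_1(x)\rceil\bigr],\qquad d_k([x],[x'])=[\lambda_k(x')-\lambda_k(x)]\quad(k\ge2),$$
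and extend $d_k$ symmetrically. For $x\le x'$ and $b\ge2$ we have
$$d_k([x],[x'])\le[b]\iff x'\le J_k(x^C,b^C)\text{ for some standard }C.\tag{6}$$
For $k=1$ this follows by taking logarithms. For $k\ge2$ it follows from $\lambda_k(F_{k-1}(x))=\lambda_k(x)+1$. In particular, $d_k$ is well defined on $\mathcal M$.

Put $\ell_k(c)=d_k(0,c)$. The following properties hold.

- **(D1)** If $a\le b\le c$, then $d_k(a,c)=\max(d_k(a,b),d_k(b,c))$. Thus $d_k$ satisfies the ultrametric inequality and has convex balls. Moreover, $d_1(a,c)=0$ only if $a=c$.
- **(D2)** The map $\ell_k$ is monotone and onto. For $c>0$ we have $0<\ell_k(c)<c$, and $d_j(\ell_k(c),c)=0$ for all $j>k$.
- **(D3)** If $d_k(a,c)=b>0$, then some point between $a$ and $c$ is at distance $b$ from both. In particular, $\mathcal M$ is dense.
- **(D4)** If $0<b\le\ell_k(c)$, then on each side of $c$ there is a point at distance $b$ from $c$ with the same value of $\ell_k$.

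Property (D1) is immediate. For (D2), use $\lambda_k\le\lambda_1$ and $x\le F_k(\lambda_k(x))$ for large $x$. For (D3), take the mean of the two values of $\lambda_k$, which is the geometric mean when $k=1$. For (D4), let $c=[x]$ and pick $\beta\in b$ with $\beta^2\le\lambda_k(x)$. Then add or subtract $\beta$ from $\lambda_k(x)$, or multiply or divide by $\beta$ when $k=1$.

A *block of level $k$* is a set of one of the following forms:

- a *closed ball* $\{x\mid d_k(c,x)\le b\}$ with $b<\ell_k(c)$;
- an *open ball* $\{x\mid d_k(c,x)<b\}$ with $0<b\le\ell_k(c)$;
- a *fibre* $\{x\mid\ell_k(x)=b\}$ with $b>0$.

Every ball lies in a fibre of its level. A singleton $\{c\}$ with $c>0$ is a closed ball of level 1. We compare the *sizes* of blocks first by level. Within a level, balls are ordered by radius, with open before closed, and the fibres all have the same, largest, size.

The two *edges* of a block are the initial segment below it and the initial segment that it generates. A *flat atom* in given parameters has the form $u\le v$, $d_k(u,v)\le w$ or $d_k(u,v)<w$, where $u,v,w$ are parameters or $0$.

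**Lemma 8.1.** *Every block has positive points on both sides. The inclusions between the edges of two blocks are effectively determined by the flat atoms in their parameters.*

*Proof.* Let $\mathcal B$ be a block of level $j$, contained in the fibre of index $e$. By (D2), the point $e$ lies below $\mathcal B$, and any $\ell_j$-preimage of a point of $\mathcal B$ lies above $\mathcal B$. For $k>j$, both points are at $d_k$-distance $0$ from every point of $\mathcal B$.

Let $\mathcal B'$ be a block of level $k$ whose size is at least that of $\mathcal B$. It is a class of a convex equivalence relation $\sim$, given by a bound on $d_k$ or by equality of $\ell_k$. The block $\mathcal B$ lies in a single class of $\sim$. It is therefore below, inside or above $\mathcal B'$.

Flat atoms decide which case holds. If $\mathcal B$ is a ball, locate its centre. If it is a fibre and $j<k$, locate $e$. If both blocks are fibres of the same level, compare their indices. It remains to see when edges coincide.

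Suppose that $\mathcal B\subseteq\mathcal B'$. If the sizes are equal, so are the blocks. Otherwise, $\mathcal B'$ extends beyond $\mathcal B$ on both sides. For $j<k$ this follows from the first paragraph. For $j=k$ it follows from (D4), applied to the radius of $\mathcal B$ if $\mathcal B$ is open, and to a slightly larger magnitude if $\mathcal B$ is closed.

Suppose that the blocks are disjoint. Then some point lies strictly between them. If $\ell_k$ takes different values on them, use density and (D2). Otherwise $\mathcal B'$ is a ball. Applying (D3) to one point of each block gives a point between them that is $\sim$-equivalent to neither. ∎

### 8.2. Quantifier elimination

**Proposition 8.2.** *The structure $(\mathcal M,\le,0,(d_k)_{k\ge1})$ has effective quantifier elimination.*

*Proof.* Consider an existential formula. By adding bound variables, we may assume that its atoms are flat in the bound variables and in expressions built from the free variables. We remove one bound variable while preserving this form.

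By a case distinction, we may assume that a given variable $x$ is the largest bound variable. If $x=0$, substitute $0$ for it. So assume $x>0$.

First consider an atom that compares $d_k(u,v)$ with $x$. If neither $u$ nor $v$ is bound, it is an order relation between $x$ and an expression in the free variables.

If $u$ is bound, then $\ell_k(u)<x$. By the ultrametric inequality, $d_k(u,v)$ compares with $x$ exactly as $\ell_k(v)$ does. If $v$ is bound too, then $\ell_k(v)<x$. Otherwise $\ell_k(v)$ is an expression in the free variables.

We may thus assume that $x$ occurs only in order relations, and in comparisons of $d_k(c,x)$ with $b$, where $c$ and $b$ differ from $x$. Distinguish cases according to how $b$ compares with $0$ and with $d_k(0,c)$. If the ball so defined contains $0$, it can be centred at $0$, and the atom then compares $\ell_k(x)$ with $b$.

In each case, an atom that contains $x$ is constant on $x>0$, or depends only on whether $x$ is below, inside or above some block. The existence of $x$ is therefore determined by the other atoms and by the order of the edges of these blocks. By Lemma 8.1, this is a computable Boolean combination of flat atoms without $x$. ∎

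**Theorem 8.3.** *The first-order theory of $(\mathcal M,\le)$, extended by the predicate $[X]$ for every VAS-definable set $X$, is decidable. The VASs are part of the input.*

*Proof.* By Theorem 7.3 and Lemma 3.5, $[X]$ is effectively defined by a positive combination of conditions $c=0$ and $c\preceq t$. Here $[x]\preceq t([y])$ means that $x\le t(y^C)$ for some standard $C$.

We translate these conditions by induction on $t$. Minima and maxima become conjunctions and disjunctions, and $c\preceq\infty$ is true. By (6), $c\preceq J_k(t_1,t_2)$ is equivalent to
$$\exists a\,\exists b\ \bigl(a\preceq t_1\wedge b\preceq t_2\wedge(c\le a\vee d_k(a,c)\le b)\bigr).$$
Now apply Proposition 8.2. Every expression without variables has the value $0$, so quantifier-free sentences can be evaluated. ∎

Lemma 2.2 turns $X\sqsubseteq Y$ into a sentence of this theory, which gives the announced result.

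**Corollary 8.4.** *Given two VAS-definable sets, and in particular two reachability sets, it is decidable whether $X\sqsubseteq Y$, and whether $X$ and $Y$ are equivalent.*

For example, let $f,g:\mathbb N^n\to\mathbb N$ be weakly computable. Their hypographs are VAS-definable. So one can decide whether there is $C$ such that $f(y)+2\le\bigl(g((y+2)^C)+2\bigr)^C$ for all $y$.

## 9. Conclusion

Up to polynomial distortion, a VAS can impose on its counters exactly the inequalities built from $\min$, $\max$ and the operations $J_k$. These inequalities can be extracted from the KLMST decomposition, and their first-order theory is decidable. The undecidability results of Rabin and Hack thus depend on distinguishing polynomially related values.

The problem of Corollary 8.4 is Ackermann-hard, since $X\sqsubseteq\emptyset$ expresses non-reachability [4, 19]. We have not analysed the complexity of our algorithm. We also do not know whether inclusion remains decidable up to constant factors, or up to bounded distance. A further question is whether pushdown VASs, which weakly compute much faster functions [20], have a similar normal form.

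## References

[1] T. van Aardenne-Ehrenfest and N. G. de Bruijn. Circuits and trees in oriented linear graphs. *Simon Stevin* 28, 1951.

[2] M. Ajdarów and A. Kučera. Deciding polynomial termination complexity for VASS programs. *CONCUR*, 2021.

[3] C. Bizière, J. Leroux and G. Sutre. Bridging the gap between plain VASS and branching VASS. *FoSSaCS*, 2026. Extended version: arXiv:2609.15869.

[4] W. Czerwiński and Ł. Orlikowski. Reachability in vector addition systems is Ackermann-complete. *FOCS*, 2021.

[5] P. Darondeau, S. Demri, R. Meyer and C. Morvan. Petri net reachability graphs: decidability status of first order properties. *LMCS* 8(4), 2012.

[6] E. Fraca and S. Haddad. Complexity analysis of continuous Petri nets. *Fundamenta Informaticae* 137, 2015.

[7] R. Guttenberg, M. Raskin and J. Esparza. Geometry of reachability sets of vector addition systems. *CONCUR*, 2023.

[8] M. Hack. The equality problem for vector addition systems is undecidable. *TCS* 2, 1976.

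[9] A. E. Holroyd and J. Propp. Rotor walks and Markov chains. In *Algorithmic Probability and Combinatorics*, AMS, 2010.

[10] J. Hopcroft and J.-J. Pansiot. On the reachability problem for 5-dimensional vector addition systems. *TCS* 8, 1979.

[11] D. E. Knuth. A generalization of Dijkstra's algorithm. *Information Processing Letters* 6, 1977.

[12] S. R. Kosaraju. Decidability of reachability in vector addition systems. *STOC*, 1982.

[13] A. Kučera, J. Leroux and D. Velan. Efficient analysis of VASS termination complexity. *LICS*, 2020.

[14] F.-V. Kuhlmann. Abelian groups with contractions I. In *Abelian Group Theory and Related Topics*, AMS, 1994.

[15] J.-L. Lambert. A structure to decide reachability in Petri nets. *TCS* 99, 1992.

[16] J. Leroux. The general vector addition system reachability problem by Presburger inductive invariants. *LMCS* 6(3:22), 2010.

[17] J. Leroux. Vector addition system reachability problem: a short self-contained proof. *POPL*, 2011.

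[18] J. Leroux. Polynomial vector addition systems with states. *ICALP*, 2018.

[19] J. Leroux. The reachability problem for Petri nets is not primitive recursive. *FOCS*, 2021.

[20] J. Leroux, M. Praveen, Ph. Schnoebelen and G. Sutre. On functions weakly computable by pushdown Petri nets and related systems. *LMCS* 15(4:15), 2019.

[21] J. Leroux and S. Schmitz. Reachability in vector addition systems is primitive-recursive in fixed dimension. *LICS*, 2019.

[22] E. W. Mayr. An algorithm for the general Petri net reachability problem. *STOC*, 1981.

[23] E. W. Mayr and A. R. Meyer. The complexity of the finite containment problem for Petri nets. *JACM* 28, 1981.

[24] F. Zuleger. The polynomial complexity of vector addition systems with states. *FoSSaCS*, 2020.
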